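\documentclass[10pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\theoremstyle{definition}
\newtheorem{example}{Example}

\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\gt{g_4^{\mathrm{top}}}
\def\n{\mathbf{n}}
\DeclareMathOperator{\Hel}{Hel}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title{Helicity and the topological slice genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the topological slice genus is an asymptotic invariant of three-dimensional flows. If an orbit equidistributes with respect to an aperiodic ergodic measure of helicity $H$, then the knot obtained by closing up an arc of duration $T$ has topological slice genus $\frac14|H|T^2+o(T^2)$, while its smooth slice genus is $\frac12|H|T^2+o(T^2)$. We also find the asymptotic cobordism distance between orbits of two different flows, in both categories.
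\end{abstract}


\maketitle

\section{Introduction}

The helicity of a divergence-free vector field was interpreted by Arnold \cite{ar} as the average linking number of its orbits. He asked which other invariants of knots and links extend to vector fields \cite[Problem 1990-16]{ar2}. The usual way to approach this problem is to follow an orbit for a time $T$, close it up to a knot, and study the growth of an invariant of this knot as $T\to\infty$. For ergodic volume-preserving fields, Gambaudo and Ghys \cite{gg} proved that the signature grows like $T^2$ times a multiple of the helicity. Baader \cite{ba} extended this to additive invariants which change boundedly under saddle moves, and also treated the smooth slice genus $g_4$. There are further results for Vassiliev invariants \cite{bm}, and for the Seifert genus of orbits of right-handed flows \cite{dr}.

The topological slice genus $\gt$, defined using locally flat surfaces in the four-ball, is not determined by this work. The signature and the smooth slice genus bound it from below and above, but these bounds differ asymptotically by a factor of two. The same gap has been studied for large torus knots since the work of Rudolph \cite{ru}, and the upper bound for the ratio $\gt/g_4$ was lowered in \cite{bfll,mc} and then to $14/27$ in \cite{bbl}. In this paper we solve Arnold's problem for the topological slice genus. We will prove that
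$$\frac{\gt(K)}{T^2}\longrightarrow\frac{|\Hel(\mu)|}{4}$$
when $K$ runs through closed-up orbit arcs, or periodic orbits, of duration $T\to\infty$ which equidistribute with respect to an aperiodic ergodic measure $\mu$. The field need not preserve volume, and its zeros are unrestricted.

The proof has a geometric part and an arithmetic part. The first builds on the flow boxes of \cite{gg} and on Baader's idea of reducing an orbit to torus links by saddle moves \cite{ba}. It replaces the orbit by a connected sum of many copies of a single knot. The second uses these copies to turn a real subspace on which a Seifert form vanishes into a rational one, and then into a locally flat surface.

Section \ref{S:orbits} defines orbit knots and collects the estimates we need on Gauss integrals. Section \ref{S:cobordisms} constructs cobordisms of genus $o(T^2)$ from orbit knots to torus knots. The main result, Theorem \ref{T:main}, is proved in Section \ref{S:genus}. Section \ref{S:applications} contains consequences for divergence-free fields, for other knot invariants and for cobordism distances.

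\section{Orbit knots} \label{S:orbits}

Throughout, $X$ is a smooth, compactly supported vector field on $\R^3$, with flow $\phi^t$ and Lipschitz constant $\kappa$. A field on a compact domain which is tangent to the boundary can be extended to such an $X$. Along any orbit we have $|\frac{d}{dt}X|\le\kappa|X|$. An ergodic invariant probability measure $\mu$ is {\em aperiodic} if it is not carried by a zero of $X$ or by a closed orbit. In this case every orbit has measure zero.

For $x\ne y$, let
$$G(x,y)=\frac{1}{4\pi}\,\frac{\det(X(x),X(y),x-y)}{|x-y|^3},$$
and let $G(x,x)=0$. The {\em helicity} of $\mu$ is $\Hel(\mu)=\iint G\,d\mu\,d\mu$. When $\mu$ is Lebesgue measure on a domain of volume one, this is the usual helicity of $X$. For piecewise smooth curves $\alpha$ and $\beta$ we also use the absolute Gauss integral
$$I(\alpha,\beta)=\frac1{4\pi}\iint\frac{|\det(\dot\alpha(s),\dot\beta(t),\alpha(s)-\beta(t))|}{|\alpha(s)-\beta(t)|^3}\,ds\,dt.$$
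For disjoint curves, $2I(\alpha,\beta)$ is the number of crossings between them, averaged over all directions of projection. In particular $I\le\frac12$ for two disjoint straight segments.

A {\em sequence of orbit knots for $\mu$} is a sequence of knots $K_i=\gamma_i\cup\alpha_i$, oriented by the flow, such that:
\begin{itemize}
\item $\gamma_i=\phi^{[0,T_i]}(x_i)$ is an orbit arc, traversed once, and $T_i\to\infty$;
\item the normalized time measures on the arcs $\gamma_i$ converge weakly to $\mu$;
\item the closing arcs $\alpha_i$ are polygonal, with a bounded number of edges, and $I(\gamma_i,\alpha_i)=o(T_i^2)$.
\end{itemize}
We call $T_i$ the {\em duration} of $K_i$. Periodic orbits are allowed, with $\alpha_i$ empty. The last condition plays the role of Arnold's system of short paths. We will see below that it can always be met.

Our first lemma implies that $G$ is integrable for every invariant probability measure, so the helicity is defined (compare \cite{ci}).

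\begin{lem} \label{L:kernel}
There is a constant $C$ such that $\int_0^1|G(x,\phi^ty)|\,dt\le C$ for all $x,y\in\R^3$.
\end{lem}
\begin{proof}
Choose $h\le1$ with $e^{\kappa h}\le1.1$. It is enough to bound the integral over an orbit arc $y(t)$ of duration at most $h$. Shift time so that $y(0)$ is a point of this arc nearest to $x$. Put $r(t)=|x-y(t)|$, $\rho=r(0)$ and $v=|X(y(0))|$; we may assume $v>0$. On the arc $|X(y(t))-X(y(0))|\le v/10$, so
$$0.9\,v|t|\le|y(t)-y(0)|\le2r(t).$$
Hence $\rho+v|t|\le4r(t)$.

Modulo $X(y(t))$, the vector $X(x)$ has length at most $\kappa r(t)$. Also,
$$x-y(t)+tX(y(t))=x-y(0)+\int_0^t\big(X(y(t))-X(y(s))\big)\,ds$$
has length at most $\rho+\kappa vt^2$. So the determinant in $G(x,y(t))$ has absolute value at most $1.1\,v\,\kappa r(t)(\rho+\kappa vt^2)$, and
$$|G(x,y(t))|\le C'\left(\frac{v\rho}{(\rho+v|t|)^2}+1\right),$$
where $C'$ depends only on $\kappa$. The first term in the parentheses has integral at most $2$.
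\end{proof}

\begin{lem} \label{L:writhe}
For a sequence of orbit knots for an aperiodic ergodic measure $\mu$,
$$\frac1{T_i^2}\int_0^{T_i}\!\!\int_0^{T_i}G(\phi^sx_i,\phi^tx_i)\,ds\,dt\longrightarrow\Hel(\mu).$$
\end{lem}
\begin{proof}
Let $\chi(x,y)$ be a continuous function with values in $[0,1]$ which equals $1$ near the diagonal and vanishes when $|x-y|\ge\eta$. Since $(1-\chi)G$ is continuous and compactly supported, its time averages converge to its integral. This integral tends to $\Hel(\mu)$ as $\eta\to0$.

Let $E_\eta$ be the closed set of pairs $(x,y)$ for which the arcs $\phi^{[0,1]}(x)$ and $\phi^{[0,1]}(y)$ are at distance at most $\eta$. By Lemma \ref{L:kernel}, the integral of $\chi|G|$ over such a pair of arcs is at most $C$, and for any other pair it is zero. Therefore
$$\int_0^{T_i}\!\!\int_0^{T_i}(\chi|G|)(\phi^sx_i,\phi^tx_i)\,ds\,dt\le C\int_{-1}^{T_i}\!\int_{-1}^{T_i}\mathbf 1_{E_\eta}(\phi^sx_i,\phi^tx_i)\,ds\,dt.$$
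After division by $T_i^2$, the upper limit of the right side is at most $C(\mu\times\mu)(E_\eta)$. As $\eta\to0$ this tends to $C(\mu\times\mu)(E_0)$, which vanishes because orbits have measure zero.
\end{proof}

We also need to compare an orbit arc $\gamma$ with a straight segment $\sigma$. Let $\vartheta$ be the angular coordinate around the line containing $\sigma$. Integrating along the whole line gives $I(\gamma,\sigma)\le\frac1{2\pi}\int_\gamma|d\vartheta|$. The last integral counts the intersections of $\gamma$, off the line, with the planes through the line. Let $u_\psi$, $0\le\psi<\pi$, be unit normals to these planes, and let $z(u)$ be the number of zeros of $u\cdot\dot\gamma$. By Rolle's theorem,
\begin{equation} \label{E:segment}
I(\gamma,\sigma)\le\frac12+\frac1{2\pi}\int_0^\pi z(u_\psi)\,d\psi.
\end{equation}

\begin{example} \label{X:closing}
Let $\gamma$ be an embedded orbit arc of duration $T$. Its unit tangent vector traces a curve of length at most $\kappa T$. By Crofton's formula, the mean of $z$ over the unit sphere is at most $\kappa T/\pi$. Join both ends of $\gamma$ by straight segments to a point chosen uniformly on a fixed large sphere around the support of $X$. Almost every choice gives a knot. The direction of each segment has bounded density, so by \eqref{E:segment} the closing arc $\alpha$ has $I(\gamma,\alpha)=O(T+1)$ on average. Thus suitable closing arcs with two edges always exist.
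\end{example}

Now fix a point $p$ with $X(p)\ne0$, and call the direction of $X(p)$ {\em vertical}. Choose $\rho>0$ so that, on the ball of radius $4\rho$ about $p$, the field is nonzero and within $30^\circ$ of $X(p)$. A segment is {\em flat} if it lies in the ball of radius $\rho$ about $p$ and makes an angle of at least $60^\circ$ with the vertical line.

\begin{lem} \label{L:flat}
There is a constant $C$ such that $I(\gamma,\sigma)\le C(T+1)$ for every orbit arc $\gamma$ of duration $T$ and every flat segment $\sigma$.
\end{lem}
\begin{proof}
Cut $\gamma$ into $O(T+1)$ pieces of duration at most $1$ and diameter at most $\rho$. A piece which leaves the ball of radius $4\rho$ stays at distance at least $2\rho$ from $\sigma$, so its contribution is bounded. On any other piece, the component of $X$ perpendicular to $\sigma$ has length at least $|X|/2$, so it turns at a rate of at most $2\kappa$. Its total absolute turning is the integral in \eqref{E:segment}.
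\end{proof}

\section{Cobordisms} \label{S:cobordisms}

All links and surfaces are oriented. For links $L$ and $L'$, let $\delta(L,L')$ be the least number of births, deaths and saddle moves which, together with isotopies, turn $L$ into $L'$. Smoothing a crossing takes one saddle move, and changing a crossing takes two. For knots, let $d(K,K')=g_4(K\#-K')$ be the smooth cobordism distance, where $-K'$ is the reversed mirror image. The total genus of the surface traced by a sequence of moves is at most the number of saddles. Discarding closed components, and joining the others by a tube if necessary, we obtain $d(K,K')\le\delta(K,K')$. Both slice genera are subadditive under connected sum, and both change by at most $d(K,K')$ when $K$ is replaced by $K'$.

\begin{lem} \label{L:delete}
Let $Z$ be a $k$-component sublink of $L\cup Z$, where $L$ is the union of the other components. If $Z$ takes part in $c$ crossings of some diagram, then $\delta(L\cup Z,L)\le2c+k$. In particular,
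$$\delta(L\cup Z,L)\le4I(Z,L\cup Z)+k.$$
\end{lem}
\begin{proof}
Suppose $c_1$ of these crossings involve $L$, and $c_2$ do not. With at most $2c_1$ saddles we lift $Z$ above $L$. Smoothing its own crossings takes $c_2$ saddles and leaves at most $k+c_2$ trivial circles, which we cap off. For the last statement, choose a direction of projection with at most the average number of crossings involving $Z$.
\end{proof}

For $n\ge1$, let $H_n$ be the torus link $T(n,n)$ and let $J_n$ be the torus knot $T(n,n+1)$. Let $H_{-n}$ and $J_{-n}$ be their mirror images, let $H_0$ be empty, and let $J_0$ be the unknot. In the standard braid diagrams, $n-1$ saddles turn $H_n$ into $J_n$, and $n$ saddles turn $J_n=T(n+1,n)$ into $H_{n+1}$. So for all integers $n$ and $n'$,
\begin{equation} \label{E:torus}
\delta(H_n,J_n)\le|n|+1,\qquad\delta(H_n,H_{n'})\le\big|\,n|n|-n'|n'|\,\big|.
\end{equation}
For a real number $q$ we write $\langle q\rangle=\sgn(q)\lfloor\sqrt{|q|}\rfloor$.

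\subsection{Parallel copies} \label{SS:parallel}

If $L$ is a framed link, $\ell(L)$ denotes the sum of all entries of its linking matrix, and $L^{(N)}$ denotes the framed link made of $N$ parallel copies of $L$. So $\ell(L^{(N)})=N^2\ell(L)$. If $U_f$ is the unknot with framing $f$, then $U_{\pm1}^{(N)}=H_{\pm N}$. The next lemma is a quantitative form of Pontryagin's classification of framed links up to cobordism (see \cite{mi}).

\begin{lem} \label{L:framed}
Let $L$ and $L'$ be nonempty framed links with $\ell(L)=\ell(L')$. Suppose that, ignoring framings, they have diagrams with a total of $c$ crossings and $k$ components. Then $\delta(L^{(N)},L'^{(N)})\le(2c+k)N$.
\end{lem}
\begin{proof}
Smooth all crossings of $L$ and fuse the resulting circles to a single unknot. Then run the same process backwards for $L'$. This gives a connected cobordism $\Sigma$ with at most $2c+k$ critical points. The Euler number of its normal bundle, relative to the given framings, is $\pm(\ell(L')-\ell(L))=0$. Since $\Sigma$ is connected, the framings extend over $\Sigma$. Take $N$ nearby parallel copies of $\Sigma$.
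\end{proof}

One consequence is that a large torus knot is close to a sum of many copies of a fixed one. For related cobordisms between torus links, see \cite{ba2}.

\begin{lem} \label{L:copies}
If $m\ge1$, $n\ge m^2$ and $k=\lfloor n/m\rfloor$, then $d(J_n,\#^{k^2}J_m)\le7n^2/m$.
\end{lem}
\begin{proof}
We pass from $J_n$ to $H_{km}$ in at most $n+2nm\le3n^2/m$ moves. Apply Lemma \ref{L:framed}, with $N=m$, to $U_1^{(k)}$ and the split union of $k^2$ copies of $U_1$. It turns $H_{km}$ into $k^2$ split copies of $H_m$ in at most $3k^2m$ moves. At most $k^2m$ further saddles give $\#^{k^2}J_m$.
\end{proof}

We will also need different numbers of copies of different components. Let $L=L_1\cup\dots\cup L_k$ be a framed link with linking matrix $(\ell_{ab})$. For a vector $\n$ of nonnegative integers, let $L^{\n}$ consist of $n_a$ parallel copies of each $L_a$. Put $|\n|=\sum n_a$ and $Q(\n)=\sum\ell_{ab}n_an_b=\ell(L^{\n})$.

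\begin{prop} \label{P:parallel}
For a fixed framed link $L$, we have $\delta(L^{\n},H_{\langle Q(\n)\rangle})=O(|\n|^{3/2})$ as $|\n|\to\infty$.
\end{prop}
\begin{proof}
Let $N=\lfloor|\n|^{1/2}\rfloor$, and let $\mathbf m$ have entries $\lfloor n_a/N\rfloor$. Draw $L$ with the blackboard framing. Each component of $L^{\n}$ then takes part in $O(|\n|)$ crossings. By Lemma \ref{L:delete}, we can pass from $L^{\n}$ to $L^{N\mathbf m}$ in $O(N|\n|)$ moves.

Write $Q(\mathbf m)=\pm(e^2+f)$ with integers $0\le f\le2e$, so that $e=O(|\n|^{1/2})$. Let $L'$ be the split union of $U_{\pm1}^{(e)}$, of $f$ copies of $U_{\pm1}$, and of $U_0$. Then $\ell(L')=\ell(L^{\mathbf m})$, and both links have diagrams with $O(|\n|)$ crossings and components. Lemma \ref{L:framed} takes us from $L^{N\mathbf m}$ to $L'^{(N)}$ in $O(N|\n|)$ moves. Another $fN^2+N$ moves remove everything except $H_{\pm eN}$. Finally, $Q(\n)\mp e^2N^2=O(|\n|^{3/2})$, and we apply \eqref{E:torus}.
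\end{proof}

\subsection{From orbits to torus knots} \label{SS:orbit}

For ergodic volume-preserving fields, a reduction of the following kind underlies \cite{ba}. We give a proof which works for every aperiodic ergodic measure.

\begin{thm} \label{T:cobordism}
Let $K_i$ be a sequence of orbit knots, of durations $T_i$, for an aperiodic ergodic measure $\mu$. If $n_i=\langle\Hel(\mu)T_i^2\rangle$, then $d(K_i,J_{n_i})=o(T_i^2)$.
\end{thm}
\begin{proof}
Fix a point $p$ in the support of $\mu$ with $X(p)\ne0$, and define flat segments using $p$. Let $0<\e<1$. Below, $C$ denotes constants which do not depend on $\e$ or $i$, while terms $o(T^2)$ may depend on $\e$. We drop the index $i$, and write $K=\gamma\cup\alpha$ and $T$.

\smallskip
{\em Step 1: Flow boxes.} In flow coordinates over a small horizontal disc through $p$, the measure $\mu$ is the product of $dt$ and a transverse measure $\nu$ without atoms. Choose a small open round horizontal disc $D$ centered at $p$, with $0<\nu(D)<\e$ and $\nu(\partial D)=0$. Let $\Omega\subset D$ be the set of points whose first return to $\overline D$ exists and lies in $D$. This set is open, the return time $\tau$ is smooth on it, and the return map $P\colon\Omega\to D$ is a smooth embedding. By recurrence and ergodicity, $\int_\Omega\tau\,d\nu=1$.

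Every sufficiently small closed round disc $D_a\subset\Omega$ with a given center $c_a$ has two properties:
\begin{enumerate}
\item $P(D_a)$ is convex;
\item $\|DP(c_a)^{-1}DP(y)-\Id\|\le\frac12$ for all $y\in D_a$.
\end{enumerate}
By the Vitali covering theorem for Radon measures \cite[Theorem 2.8]{ma}, there are disjoint discs $D_1,\dots,D_k$ with these properties, with $\nu(\partial D_a)=0$, and with $\sum_a\int_{D_a}\tau\,d\nu>1-\e$.

Let $y_0,\dots,y_n$ be the successive points where the interior of $\gamma$ meets $D$. Call an index $j<n$ {\em good} if $y_j$ lies in some $D_a$; in this case $y_{j+1}=P(y_j)$. The flow boxes over $D$ and the $D_a$ have $\mu$-null boundaries. So, for large $i$, equidistribution gives $n\le2\e T$, and the arcs from $y_j$ to $y_{j+1}$ with $j$ good have total duration at least $(1-2\e)T$.

\smallskip
{\em Step 2: Cutting the knot.} Choose generic heights $0<\eta_0<\dots<\eta_{n-1}$ above $D$, as small as we like for the given $K$. At height $\eta_j$, join the strands through $y_j$ and $y_{j+1}$ by a horizontal path with two edges which is nearly straight and misses the rest of $K$. Perform a saddle move along a thin half-twisted band following this path. Each long side of the band can be made of two flat segments. Since the heights increase, these $n$ moves split off loops $k_0,\dots,k_{n-1}$. The loop $k_j$ follows the orbit from just after $y_j$ to just after $y_{j+1}$, and returns along one side of a band.

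Let $\mathcal L$ be the union of the loops $k_j$ with $j$ good, and let $Z$ be the union of the remaining components. Then $Z$ consists of orbit arcs of total duration at most $3\e T$, at most $4n$ flat segments, and $\alpha$. By Lemmas \ref{L:kernel} and \ref{L:flat} and the hypothesis on $\alpha$, we have $I(Z,\mathcal L\cup Z)\le C\e T^2+o(T^2)$. Lemma \ref{L:delete} now gives
\begin{equation} \label{E:cut}
\delta(K,\mathcal L)\le C\e T^2+o(T^2).
\end{equation}

For any link, let $\lambda$ denote the sum of the linking numbers over ordered pairs of distinct components. We compute $\lambda(\mathcal L)$ by Gauss integrals and compare it with the integral in Lemma \ref{L:writhe}. The discarded orbit arcs and the flat segments contribute at most $C\e T^2+o(T^2)$ to the difference. Pairs of points on the same good loop contribute $o(T^2)$, by Lemma \ref{L:kernel} and the boundedness of $\tau$ on the discs $D_a$. Hence
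\begin{equation} \label{E:linking}
|\lambda(\mathcal L)-\Hel(\mu)T^2|\le C\e T^2+o(T^2).
\end{equation}

\smallskip
{\em Step 3: Moving the loops onto ribbons.} Fix a small $h>0$, and identify $B=\phi^{[0,h]}(\overline D)$ with $\overline D\times[0,h]$. For $y\in\bigcup D_a$, the arc $\beta(y)=\phi^{[h,\tau(y)]}(y)$ runs outside $B$ from $(y,h)$ to $(P(y),0)$. These arcs are disjoint. Let $Y$ be the set of points $y_j$ with $j$ good. Then $\mathcal L$ consists of the arcs $\beta(y)$, $y\in Y$, together with a braid in $B$.

We draw braids using a linear function $\xi$ on the plane of $D$. Choose $\xi$ so that it separates the points $c_a$, separates the points $P(c_a)$, and separates $y_0,\dots,y_n$ for every $i$. In the braid of $\mathcal L$ the points move one at a time, and $\xi$ is monotone along each move. So this braid has at most $n^2$ crossings.

Independently of $i$, choose short segments $S_a\subset D_a$ through $c_a$ such that $\xi$ is injective on $\bigcup S_a$ and on $\bigcup P(S_a)$. Assign distinct points $y^*\in S_a$ to the points $y\in Y\cap D_a$, in the order of their orthogonal projections to the line of $S_a$. Put $y(u)=(1-u)y+uy^*$ for $0\le u\le1$. If $y\ne y'$ lie in the same disc, then $y(u)-y'(u)$ is nonzero and stays in a sector of angle at most $90^\circ$. So we can isotope $\mathcal L$ by sliding its arcs through the positions $\beta(y(u))$. This multiplies the braid by the braid traced by the points $y(u)$ at one end, and by the inverse of the braid traced by the points $P(y(u))$ at the other.

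The first motion is linear, so it has at most $n^2/2$ crossings. In the second, we claim that each difference $P(y(u))-P(y'(u))$ stays in an open half-plane bounded by a line through the origin. If $y$ and $y'$ lie in different discs, this follows from (1), since disjoint compact convex sets are separated by a line. If both lie in $D_a$, then by (2) the image of the difference under $DP(c_a)^{-1}$ is within $30^\circ$ of $y(u)-y'(u)$. It therefore stays in a sector of angle at most $150^\circ$, which proves the claim. Half-planes are convex, so the straight homotopy from the second motion to the linear motion with the same endpoints has no collisions. Thus this braid also has a diagram with at most $n^2/2$ crossings.

We have now isotoped $\mathcal L$ so that outside $B$ it lies on the ribbons $\bigcup_{y\in S_a}\beta(y)$, and inside $B$ it is a braid with at most $2n^2$ crossings.

\smallskip
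{\em Step 4: Comparison with parallel copies.} Close each ribbon to an annulus by a strip in $B$, ruled by arcs from $(P(y),0)$ to $(y,h)$ for $y\in S_a$. Place the strips in different layers, with a half twist in a strip if $P$ reverses the order given by $\xi$. We can do this so that any two of the ruling arcs cross at most once in the diagram. The annuli define a framed link $L=L_1\cup\dots\cup L_k$ which does not depend on $i$.

Let $\n$ have entries $|Y\cap D_a|$. The links $\mathcal L$ and $L^{\n}$ differ only in their braids in $B$. These braids have the same permutation, and at most $3n^2$ crossings in total. So $\delta(\mathcal L,L^{\n})$ and $|\lambda(\mathcal L)-\lambda(L^{\n})|$ are both at most $3n^2\le C\e T^2$. Since $\lambda(L^{\n})=Q(\n)-\sum\ell_{aa}n_a$, inequality \eqref{E:linking} gives
$$|Q(\n)-\Hel(\mu)T^2|\le C\e T^2+o(T^2).$$
Combining this with \eqref{E:cut}, Proposition \ref{P:parallel} and \eqref{E:torus}, we find
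$$\delta\big(K,J_{\langle\Hel(\mu)T^2\rangle}\big)\le C\e T^2+o(T^2).$$
Since $\e$ was arbitrary, the theorem follows.
\end{proof}

\section{Topological slice genus} \label{S:genus}

By Theorem \ref{T:cobordism} and Lemma \ref{L:copies}, we need locally flat surfaces only for connected sums of many copies of a fixed knot. In other words, we need to bound a stable genus in the sense of Livingston \cite{li}. We will do this by studying {\em null subspaces} of the Seifert form $V$, meaning subspaces $W$ with $V(w,w')=0$ for all $w,w'\in W$.

\subsection{Null subspaces and surfaces} \label{SS:null}

Let $\Lambda=\Z[t^{\pm1}]$, with the involution $t\mapsto t^{-1}$. We write $M^*$ for the conjugate transpose of a matrix $M$. A Hermitian $n\times n$ matrix $A$ with nonzero determinant {\em presents} the pairing $(x,y)\mapsto x^*A^{-1}y\in\Q(t)/\Lambda$ on $\Lambda^n/A\Lambda^n$. Changing basis, or adding or removing a block summand which is invertible over $\Lambda$, does not change this pairing. We use two known results. The second rests on Freedman's disc theorem \cite{fq}.

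\begin{prop} \label{P:ko} \cite{ko}, \cite[Section 2]{bf}
Write the Seifert matrix of a genus $g$ Seifert surface for $K$, in a symplectic basis, as $\left(\begin{smallmatrix}B&C+\Id\\C^T&D\end{smallmatrix}\right)$, with symmetric $g\times g$ blocks $B$ and $D$. Then the Blanchfield pairing on the Alexander module of $K$ is presented by
$$A(t)=\begin{pmatrix}B&-t\Id+(1-t)C\\-t^{-1}\Id+(1-t^{-1})C^T&(1-t)(1-t^{-1})D\end{pmatrix}.$$
\end{prop}

\begin{prop} \label{P:fl} \cite[Theorem 1.1]{fl}
If the Blanchfield pairing of $K$ is presented by a Hermitian matrix $A(t)$ of size $2h$ such that $A(1)$ has signature zero, then $\gt(K)\le h$.
\end{prop}

Null subspaces were used by Taylor \cite{ta} to bound the slice genus from below. When the Alexander module has few generators, they also bound it from above.

\begin{lem} \label{L:upper}
Suppose the Seifert form of a genus $g$ Seifert surface for $K$ has a rational null subspace of dimension $s$, and the Alexander module of $K$ is generated by $r$ elements. Then $\gt(K)\le g-s+r$.
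\end{lem}
\begin{proof}
The integral points of the null subspace form a primitive sublattice on which the intersection form vanishes. So we can choose a symplectic basis whose first $s$ vectors span it. Let $A$ be the matrix of Proposition \ref{P:ko}. Its upper left $s\times s$ block is zero. Also $A(1)$ has signature zero, since it is invertible and has a zero block of half its size.

Let $E$ consist of the first $s$ rows of $A$. The cokernel of $E$ is a quotient of the Alexander module, so there is an $s\times r$ matrix $F$ for which $(E\ \,F)$ maps onto $\Lambda^s$. Let $\iota$ be the $2g\times s$ matrix of the inclusion of the first $s$ coordinates, and put
$$A'=A\oplus\begin{pmatrix}0&\Id_r\\\Id_r&0\end{pmatrix},\qquad Y=\begin{pmatrix}\iota\\F^*\\0\end{pmatrix}.$$
Then $Y^*A'=(E\ \,0\ \,F)$, and so $Y^*A'Y=E\iota=0$. Since $Y^*A'$ is onto, there is a matrix $Z$ with $Y^*A'Z=\Id_s$. The columns of $Y$ and $Z$ have Gram matrix $\left(\begin{smallmatrix}0&\Id_s\\\Id_s&Z^*A'Z\end{smallmatrix}\right)$. This matrix is invertible over $\Lambda$, and has signature zero at $t=1$. So these columns span a free orthogonal summand.

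The orthogonal complement is projective, and hence free, since finitely generated projective $\Lambda$-modules are free \cite{sw}. The restriction of $A'$ to the complement has size $2(g+r-s)$, presents the Blanchfield pairing of $K$, and has signature zero at $t=1$. Now apply Proposition \ref{P:fl}.
\end{proof}

\subsection{From real to rational subspaces} \label{SS:rational}

For a bilinear form $V$, let $V_\pm=V\pm V^T$. A real null subspace is {\em regular} if, for a basis $w_1,\dots,w_s$, the $2s$ linear forms $V_+(w_j,\cdot)$ and $V_-(w_j,\cdot)$ are linearly independent. The first half of the next proof is an elementary instance of approximation by totally real points, which holds in much greater generality by a theorem of Moret-Bailly \cite{mb}.

\begin{lem} \label{L:rational}
Let $V$ be a bilinear form on $\Q^n$ with $V_+$ nondegenerate. Suppose $V$ has a regular real null subspace of dimension $s\le n/4$. Then, for some $N\ge1$, the orthogonal sum of $N$ copies of $V$ has a rational null subspace of dimension $Ns$.
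\end{lem}
\begin{proof}
Let $w_1,\dots,w_s$ be a basis of the real subspace. We claim that for every $j\le s$ and $\e>0$ there are a totally real number field $F$ and vectors $v_1,\dots,v_j\in F^n$ with the following properties. They span a null subspace, and every embedding $F\to\R$ sends each $v_l$ to within $\e$ of $w_l$. We use induction on $j$, starting with $j=0$.

Let $M\subset\R^n$ be the common kernel of the forms $V_\pm(w_l,\cdot)$ with $l<j$. It has codimension $2(j-1)$, so $V_+$ has rank at least $n-4(j-1)\ge4$ on $M$. The vector $w_j$ lies in $M$ and is isotropic. By regularity, $V_+(w_j,\cdot)$ does not vanish on $M$. So there is an isotropic vector $e\in M$ with $V_+(w_j,e)=1$. There is also a vector $b\in M$, orthogonal to $w_j$ and $e$ for $V_+$, with $V_+(b,b)\ne0$. For small $\eta\ne0$, the vector
$$w'=w_j+\eta b-\tfrac12\eta^2V_+(b,b)\,e$$
is isotropic, lies within $\e/2$ of $w_j$, and has $V_+(w_j,w')\ne0$. Fix such an $\eta$. On the line $(1-x)w_j+xw'$, the quadratic form of $V_+$ is $2x(1-x)V_+(w_j,w')$, with simple roots at $x=0$ and $x=1$.

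Choose $F$ and $v_1,\dots,v_{j-1}$ by induction, with an accuracy much finer than $\e$. Let $\Pi$ be the projection onto the common kernel of the forms $V_\pm(v_l,\cdot)$, $l<j$, which is orthogonal for the standard inner product. Its entries are rational functions of the $v_l$, with rational coefficients, and they are regular at $(w_1,\dots,w_{j-1})$. So $\Pi$ is defined over $F$, and all its real conjugates are close to the orthogonal projection onto $M$. Take rational vectors $q$ and $q'$ close to $w_j$ and $w'$, and put $v(x)=(1-x)\Pi q+x\,\Pi q'$.

If all these approximations are close enough, every real conjugate of the quadratic polynomial $V_+(v(x),v(x))\in F[x]$ has two real roots, one near $0$ and one near $1$. A root $x_0$ therefore generates a totally real extension of $F$. Every conjugate of $v_j=v(x_0)$ is close to $w_j$ or to $w'$, and so is within $\e$ of $w_j$. By construction $V(v_l,v_j)=V(v_j,v_l)=0$ for all $l\le j$. This proves the claim.

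Now take $j=s$, with $\e$ so small that the $v_l$ are linearly independent. Let $m=[F:\Q]$. The rational bilinear form $\mathrm{Tr}_{F/\Q}\circ V$ on $F^n$ vanishes on the $F$-span of the $v_l$, which has dimension $ms$ over $\Q$. This form is the tensor product of $V$ with the trace form of $F$. Since $F$ is totally real, the trace form can be diagonalized with positive rational entries $c_1,\dots,c_m$. Each $c_l$ is the norm of a rational quaternion, by the four-square theorem. Multiplication by this quaternion shows that the diagonal form $(c_l,c_l,c_l,c_l)$ is isometric to $(1,1,1,1)$. So four copies of $\mathrm{Tr}_{F/\Q}\circ V$ are isometric to $4m$ copies of $V$, and we may take $N=4m$.
\end{proof}

\subsection{The asymptotic genus} \label{SS:asymptotic}

Let $\sigma_\theta(K)$ be the signature of $(1-\omega)V+(1-\bar\omega)V^T$, where $V$ is a Seifert matrix and $\omega=e^{2\pi i\theta}$. Recall that $|\sigma_{1/2}(K)|\le2\gt(K)$ (see \cite{po} for locally flat surfaces). Suppose $0<\theta<1$ and $\omega$ is not a root of the Alexander polynomial of $T(p,q)$. Then $-\sigma_\theta(T(p,q))$ is the number of pairs $0<j<p$, $0<l<q$ with $\theta<j/p+l/q<\theta+1$, minus the number of remaining pairs \cite{lit}. Comparing this count with an area gives, uniformly in $\theta$,
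\begin{equation} \label{E:signature}
\sigma_\theta(J_{-m})=2\theta(1-\theta)m^2+O(m).
\end{equation}

\begin{prop} \label{P:stable}
There is a constant $C$ such that for each $m\ge1$ there is an $N\ge1$ with
$$\gt(\#^NJ_m)\le N\left(\frac{m^2}4+Cm\right).$$
\end{prop}
\begin{proof}
We may assume that $m$ is large, and work with the mirror image $J_{-m}$. Let $V$ be the Seifert form of its fiber surface, which has genus $g=m(m-1)/2$. The monodromy $V^{-1}V^T$ preserves $V$. Its eigenvalues are the roots of the Alexander polynomial, which are distinct, non-real and of modulus one. So $\R^{2g}$ is a $V$-orthogonal sum of $g$ planes, on each of which the monodromy is conjugate to a rotation. Both $V_+$ and $V_-$ are nondegenerate. Hence we can identify each plane with $\mathbb C$ so that
$$V(z,z')=a\,\mathrm{Re}(\bar zz')+\mathrm{Im}(\bar zz')$$
for some real $a\ne0$. We call the plane {\em positive} or {\em negative} according to the sign of $a$.

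The Hermitian form defining $\sigma_\theta$ has eigenvalues $4\sin^2(\pi\theta)(a\pm\cot\pi\theta)$ on this plane. Since the Alexander roots are simple, the values of $|a|$ on different planes are distinct. For generic $\theta\in(0,\frac12]$ the plane contributes $2\sgn(a)$ to $\sigma_\theta$ if $|a|>\cot\pi\theta$, and $0$ otherwise. By \eqref{E:signature} with $\theta=\frac12$, there are $\frac38m^2+O(m)$ positive planes and $\frac18m^2+O(m)$ negative ones. Moreover, since $\theta(1-\theta)$ is largest at $\theta=\frac12$,
$$\sum_{|a|<\cot\pi\theta}\sgn(a)=\frac{\sigma_{1/2}-\sigma_\theta}{2}\ge-C'm$$
for a constant $C'$.

Go through the planes in order of increasing $|a|$, and match each negative plane with an earlier unmatched positive plane whenever there is one. By the last inequality, at most $C'm$ negative planes are left unmatched. There are enough positive planes left over to add a second one to each matched pair. We obtain $\frac18m^2-O(m)$ disjoint triples of planes, with parameters satisfying
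$$a_1>0,\qquad a_2>0,\qquad a_3<-a_1.$$

For each triple, define positive numbers $c_1$ and $c_2$ by
$$c_2^2=\frac{-a_3-a_1}{a_1+a_2},\qquad c_1^2=1+c_2^2,$$
and embed $\mathbb C$ in the sum of the three planes by $z\mapsto(c_1z,c_2\bar z,\bar z)$. The pullback of $V$ is
$$(a_1c_1^2+a_2c_2^2+a_3)\,\mathrm{Re}(\bar zz')+(c_1^2-c_2^2-1)\,\mathrm{Im}(\bar zz')=0,$$
so the image is a null plane. It is regular. Indeed, suppose $V_+(w,\cdot)=V_-(w',\cdot)$, where $w$ and $w'$ are the images of $z$ and $z'$. Comparing the norms of these linear forms on the first and third planes gives $a_1|z|=|z'|=|a_3||z|$, and so $z=z'=0$.

Different triples are orthogonal, so the sum of these null planes is a regular null subspace. After discarding $O(m)$ triples, its dimension $s=\frac14m^2-O(m)$ is at most $2g/4$. By Lemma \ref{L:rational}, for some $N$ the Seifert form of $\#^NJ_{-m}$ has a rational null subspace of dimension $Ns$. The knot $J_{-m}$ is the closure of an $m$-strand braid, so its Alexander module is generated by $m$ elements. Lemma \ref{L:upper} gives
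$$\gt(\#^NJ_{-m})\le N(g-s+m)=N\left(\frac{m^2}4+O(m)\right).\qedhere$$
\end{proof}

We can now prove our main result.

\begin{thm} \label{T:main}
Let $K_i$ be a sequence of orbit knots, of durations $T_i$, for an aperiodic ergodic measure $\mu$. Then
$$\lim_{i\to\infty}\frac{\gt(K_i)}{T_i^2}=\frac{|\Hel(\mu)|}4.$$
\end{thm}
\begin{proof}
Fix $m$, and take $N$ from Proposition \ref{P:stable}. Let $n\ge m^2$ and $k=\lfloor n/m\rfloor$. Group the summands of $\#^{k^2}J_m$ into blocks of $N$, with fewer than $N$ left over. By subadditivity and Lemma \ref{L:copies},
$$\gt(J_n)\le k^2\left(\frac{m^2}4+Cm\right)+Nm^2+\frac{7n^2}m.$$
Letting $n\to\infty$ and then $m\to\infty$ gives $\limsup\gt(J_n)/n^2\le\frac14$. The signature bound and \eqref{E:signature} give the opposite inequality for the lower limit. Hence
\begin{equation} \label{E:quarter}
\gt(J_{\pm n})=\frac{n^2}4+o(n^2).
\end{equation}
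By Theorem \ref{T:cobordism}, $\gt(K_i)=\gt(J_{n_i})+o(T_i^2)$, where $n_i^2=|\Hel(\mu)|T_i^2+O(T_i)$. If $\Hel(\mu)=0$ then $J_{n_i}$ is the unknot, and otherwise we apply \eqref{E:quarter}.
\end{proof}

\begin{rem}
The proof gives no useful rate of convergence. The number $N$ depends on the degree of the field constructed in Lemma \ref{L:rational}, and the error in Theorem \ref{T:cobordism} depends on the speed of equidistribution.
\end{rem}

\section{Applications} \label{S:applications}

\subsection{Divergence-free fields} \label{SS:volume}

We first return to Arnold's setting. Suppose $X$ is divergence-free on a compact domain $M\subset\R^3$ and tangent to its boundary. By the ergodic decomposition and Birkhoff's theorem, the orbit of almost every $x\in M$ equidistributes with respect to an ergodic measure $\mu_x$. For almost every $x$ which is neither fixed nor periodic, $\mu_x$ is aperiodic. Let $K(x,T)$ be the arc $\phi^{[0,T]}(x)$, closed up as in Section \ref{S:orbits} (for instance, as in Example \ref{X:closing}). Applying Theorem \ref{T:main} to arbitrary sequences $T_i\to\infty$ gives the following.

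\begin{cor} \label{C:volume}
For almost every $x\in M$ which is neither fixed nor periodic,
$$\lim_{T\to\infty}\frac{\gt(K(x,T))}{T^2}=\frac{|\Hel(\mu_x)|}4.$$
In particular, if $M$ has volume one and the flow is ergodic, the limit is almost everywhere one quarter of the absolute value of the helicity of $X$.
\end{cor}

\subsection{Subadditive invariants} \label{SS:subadditive}

Theorem \ref{T:cobordism} also applies to other invariants which are not additive. The next corollary is a counterpart, for such invariants, of Baader's theorem \cite{ba}.

\begin{cor} \label{C:subadditive}
Let $f$ be a real-valued knot invariant such that $f(K\#K')\le f(K)+f(K')$ and $|f(K)-f(K')|\le C\,d(K,K')$ for all knots. Then the limits $c_\pm=\lim_{n\to\infty}f(J_{\pm n})/n^2$ exist. For orbit knots as in Theorem \ref{T:main}, $f(K_i)/T_i^2$ converges to $c_+\Hel(\mu)$ if $\Hel(\mu)\ge0$, and to $c_-|\Hel(\mu)|$ if $\Hel(\mu)\le0$.
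\end{cor}
\begin{proof}
The sequence $f(J_n)/n^2$ is bounded, since $g_4(J_n)\le n^2$. By Lemma \ref{L:copies} and subadditivity, its upper limit is at most $f(J_m)/m^2+7C/m$ for every $m$. So its upper limit is at most its lower limit. The same argument applies to the mirror images. Now use Theorem \ref{T:cobordism}.
\end{proof}

For example, $g_4(J_n)=n(n-1)/2$ by the theorem of Kronheimer and Mrowka \cite{km}. So $g_4(K_i)/T_i^2\to|\Hel(\mu)|/2$, in agreement with the volume-preserving case treated in \cite{ba}. Together with Theorem \ref{T:main}, this gives:

\begin{cor} \label{C:ratio}
If $\Hel(\mu)\ne0$, then $\gt(K_i)/g_4(K_i)\to\frac12$. In particular, this holds for any sequence of periodic orbits which equidistributes with respect to an aperiodic ergodic measure of nonzero helicity.
\end{cor}

\subsection{Cobordism distance} \label{SS:distance}

Finally, we compare orbits of two different flows. Their difference in helicity is the only obstruction to a cobordism of genus $o(T^2)$, whether smooth or locally flat.

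\begin{cor} \label{C:distance}
Let $K_i$ and $K_i'$ be sequences of orbit knots with the same durations $T_i$, for aperiodic ergodic measures $\mu$ and $\mu'$ of two vector fields. Then
$$\frac{g_4(K_i\#-K_i')}{T_i^2}\longrightarrow\frac{|\Hel(\mu)-\Hel(\mu')|}2,\qquad\frac{\gt(K_i\#-K_i')}{T_i^2}\longrightarrow\frac{|\Hel(\mu)-\Hel(\mu')|}4.$$
\end{cor}
\begin{proof}
Let $n=\langle\Hel(\mu)T_i^2\rangle$ and $n'=\langle\Hel(\mu')T_i^2\rangle$. By Theorem \ref{T:cobordism}, the knot $K_i\#-K_i'$ is within distance $o(T_i^2)$ of $J_n\#J_{-n'}$. By \eqref{E:torus}, a further $O(T_i)$ moves give the split union of $H_n$ and $H_{-n'}$. This link consists of parallel copies of two split unknots with framings $\pm1$. By Proposition \ref{P:parallel} and \eqref{E:torus}, it is $o(T_i^2)$ moves away from $J_{\langle q\rangle}$, where $q=(\Hel(\mu)-\Hel(\mu'))T_i^2$. The two limits now follow from \cite{km} and \eqref{E:quarter}.
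\end{proof}

\end{document}
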